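\documentclass[12pt]{article}
\usepackage{a4,times,amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{\sc Theorem}
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\newcommand{\pf}{{\it Proof:\quad}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\begin{center}
{\bf A MEAN SQUARE DIVISOR BOUND FOR MATRIX GROUPS\\ OVER NUMBER FIELDS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We determine the subgroups of $\GL_n$ over a number field in which the divisor bound holds in mean square. They are those with no non-trivial unipotent element. The estimate has the optimal order in both the height and the degree of the field, with a constant depending only on $n$. As an application, any two sets of rational orthogonal matrices, or of non-zero elements of a rational division algebra, of height at most $H$ satisfy $|AB|\gg_\epsilon H^{-\epsilon}|A||B|$.
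\end{abstract}

\section{\rm Introduction}

Let $K$ be a number field of degree $D$. To each $\gamma\in\GL_n(K)$ is attached the absolute Weil height $H(\gamma)$ of its entries (see Section \ref{local} for the definition). The multiplicative energy of two finite sets $A,B\subset\GL_n(K)$ is
\[
E(A,B)=\#\{(a,b,a',b')\in A\times B\times A\times B\ :\ ab=a'b'\}.
\]
The diagonal solutions give $E(A,B)\geq |A||B|$. When $A$ and $B$ consist of positive integers up to $H$, Wigert's bound for the divisor function [7, Theorem 317] shows that this is nearly an equality:
\begin{equation}\label{wigert}
E(A,B)\leq \exp\Big(c\,\frac{\log H}{\log\log H}\Big)|A||B|.
\end{equation}

The divisor bound itself does not survive the loss of commutativity. An odd prime $p$ has $8(p+1)$ factorizations $a\bar a$ in the integral quaternions. (For the number of factorizations of an integer matrix, see [2].) Its consequence (\ref{wigert}) may survive all the same. We say that a subgroup $\Gamma\subset\GL_n(K)$ {\it satisfies the divisor bound in mean square} if $E(A,B)\ll_\epsilon H^\epsilon|A||B|$ for every $\epsilon>0$ and all sets $A,B\subset\Gamma$ of height at most $H$. The problem is to decide which groups do.

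Two lines of work bear on it. The product theorems of Chang [3] and of Breuillard, Green and Tao [1] apply to sets of any height, but they gain only a small power over the trivial bound. Razborov [12] obtained the optimal exponent for triple products in free groups. The second line begins with Haagerup's convolution inequality for free groups [6], which Valette [13] conjectured to hold for cocompact lattices in semisimple groups. Ramagge, Robertson and Steger [11] and Lafforgue [8] proved this for ${\rm SL}_3$. Ma, Tiwari and Yu [10] have recently proved a subexponential form of the inequality in every rank, with a loss of $\exp(CR\sqrt{\log\log R/\log R})$ on a ball of radius $R$. Their theorem gives the divisor bound in mean square for a fixed cocompact $S$-arithmetic lattice.

In these convolution inequalities the constants depend on the lattice, and so only finitely many primes, named in advance, may occur in the denominators. The content of (\ref{wigert}) is that all primes may occur at once. For definite quaternion algebras one can turn to unique factorization, each local building being a tree. We know of no earlier bound of the strength $H^\epsilon$ for ${\rm O}_n(\Q)$ with $n\geq5$, or for the multiplicative group of a division algebra of degree at least $3$.

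In this paper we solve the problem for every $n$ and every number field, with an estimate of exactly the shape (\ref{wigert}).

\subsection{\rm Main Theorem}

For finitely supported functions $f,g$ on a group, write $(f*g)(\gamma)=\sum_{ab=\gamma}f(a)g(b)$. Thus $E(A,B)=\|1_A*1_B\|_2^2$.

\begin{thm}\label{main}
For each $n\geq1$ there is a constant $c_n$ with the following property. Let $K$ be a number field of degree $D$, and let $\Gamma$ be a subgroup of $\GL_n(K)$ with no unipotent element other than the identity. Let $H\geq3$. If $f,g:\Gamma\to\mathbb{C}$ are supported on elements of height at most $H$, then
\[
\|f*g\|_2\leq\exp\Big(c_nD\,\frac{\log H}{\log\log H}\Big)\|f\|_2\|g\|_2 .
\]
\end{thm}

The group $\Gamma$ need not be finitely generated. The constant depends neither on $\Gamma$ nor on the discriminant of $K$.

\subsection{\rm Applications}

The hypothesis on $\Gamma$ is also necessary, so that the question above has a complete answer.

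\begin{cor}\label{iff}
A subgroup of $\GL_n(K)$ satisfies the divisor bound in mean square if and only if it has no unipotent element other than the identity.
\end{cor}

Next we have a product theorem with the best possible exponent for sets that are not too sparse relative to their height.

\begin{cor}\label{products}
Let $\Gamma$ and $H$ be as in Theorem \ref{main}, and let $A_1,\ldots,A_k\subset\Gamma$ consist of elements of height at most $H$. Then
\[
|A_1A_2\cdots A_k|\geq\exp\Big(-c_{n,k}D\,\frac{\log H}{\log\log H}\Big)|A_1||A_2|\cdots|A_k|,
\]
where $c_{n,k}$ depends only on $n$ and $k$.
\end{cor}

Every group of unitary matrices with entries in $K\subset\mathbb{C}$ satisfies the hypothesis, as does the group of $K$-points of an anisotropic reductive group. We record the two examples mentioned above.

\begin{cor}\label{examples}
Let $H\geq3$, and let $A$ and $B$ be either

{\rm (i)} sets of $n\times n$ rational orthogonal matrices, each having a common denominator at most $H$; or

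{\rm (ii)} sets of non-zero elements of a finite-dimensional division algebra over $\Q$, whose coordinates in a fixed basis are integers of absolute value at most $H$.

\noindent Then {\rm (\ref{wigert})} holds, and $|AB|\geq\exp(-c\log H/\log\log H)|A||B|$. The constant $c$ depends only on $n$ in case {\rm (i)}, and only on the algebra and its basis in case {\rm (ii)}.
\end{cor}

The corollaries are proved in sub-section \ref{cor-proofs}.

\subsection{\rm Strength of method}

Theorem \ref{main} is optimal in both $H$ and $D$, up to the value of $c_n$. To see this, let $p_1,\ldots,p_k$ be the first $k$ primes that split completely in the Hilbert class field of $K$. Each of the $D$ prime ideals of $K$ above $p_i$ has a generator of logarithmic height at most $D^{-1}\log p_i+O_K(1)$. Let $A$ be the set of products of subsets of these $kD$ generators, viewed as scalar matrices. Then $E(A,A)=(3/2)^{kD}|A|^2$, and one may take $\log H=(1+o(1))k\log k$ as $k\to\infty$.

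The heights of both $f$ and $g$ must be restricted. If $A\subset\Q^\times$ is the set of primes up to $H$ and $B$ is a large box in the group they generate, then $E(A,B)$ is close to $|A|^2|B|$. In particular the operator norm estimates known for lattices have no analogue here. Our method gives nothing for sets with fewer than $\exp(D\log H/\log\log H)$ elements, and the value of $c_n$ it produces is very large.

We take our starting point from Ma, Tiwari and Yu [10, Sections 2--4]. They compress a convolution operator to a ball, using the norm localization of [4], expand a power of it as a sum over paths, and attach a centre to each path. A Hilbert--Schmidt estimate then saves one factor of the operator norm. Our inequality (\ref{HS}) is a form of their Lemma 2.2.

Their argument takes place in a ${\rm CAT}(0)$ space of finite asymptotic Assouad--Nagata dimension. The height is an $\ell^1$-sum over infinitely many places, and the space it defines has neither property. We replace finite dimension by a random rounding in which each place chooses its own scale, most places being left alone (Proposition \ref{round}). The cost of this rounding behaves like a power of the divisor function, and this is the source of the factor in Theorem \ref{main}. We replace ${\rm CAT}(0)$ midpoints by quantiles, whose stability comes from submodularity (Proposition \ref{centres}). Finally, counting the possible centres as in [10] would lose too much. We use them instead to build a new operator on a ball of half the radius, so that the estimate improves itself (Proposition \ref{halve}).

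\section{\rm Consequences of the Iwasawa and Cartan decompositions}\label{local}

Throughout, $C$ denotes a positive constant that may change from line to line. It depends only on $n$ and on any parameter shown as a subscript. The constants $c_1,c_2,c_3$ are fixed and depend only on $n$.

Normalize the absolute values $|\cdot|_v$ of $K$ so that the product formula holds. At a complex place $|\cdot|_v$ is then the square of the usual modulus. The height of $\gamma=(\gamma_{ij})$ is
\[
H(\gamma)=\prod_v\max\big(1,\max_{i,j}|\gamma_{ij}|_v\big)^{1/D}.
\]
Let $q_v$ be the size of the residue field if $v$ is finite, and put $q_v=e$ or $e^2$ according as $v$ is real or complex. Thus $\sum_{v|\infty}\log q_v=D$.

Let $U_v$ be the standard maximal compact subgroup of $\GL_n(K_v)$, and put $X_v=\GL_n(K_v)/U_v$. By the Cartan decomposition, any $x,y\in X_v$ can be written as $x=haU_v$ and $y=hU_v$ with $a={\rm diag}(a_1,\ldots,a_n)$. Define
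\[
\ell_v(x,y)=\sum_i\log^+|a_i|_v,\qquad d_v(x,y)=\ell_v(x,y)+\ell_v(y,x),
\]
and $\deg_v(gU_v)=\log|\det g|_v$. The number $\exp\ell_v(gU_v,hU_v)$ is the operator norm of $h^{-1}g$ on the full exterior algebra of $K_v^n$, squared if $v$ is complex. Hence $\ell_v$ is well defined and satisfies the triangle inequality, and $d_v$ is a metric. At a finite place $d_v$ takes its values in $\Z\log q_v$.

Let $X=\GL_n(\mathbb{A}_K)/\prod_vU_v$ be the restricted product of the $X_v$, and put
\[
\ell=\frac1D\sum_v\ell_v,\qquad d=\frac1D\sum_vd_v,\qquad\deg=\frac1D\sum_v\deg_v .
\]
All three are invariant under $\GL_n(K)$, and
\begin{equation}\label{degree}
\ell(x,y)-\ell(y,x)=\deg x-\deg y .
\end{equation}
For $r\geq1$ we write $\omega(r)=r/\log(r+2)$. This function is increasing and bounded away from zero, and $\omega(2r)\leq2\omega(r)$.

\subsection{\rm Rounding}

The first lemma is a form of the finiteness of the Nagata dimension of buildings and symmetric spaces, due to Lang and Schlichenmaier [9]. We include a proof because uniformity in $v$ is essential.

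\begin{lemma}\label{localround}
There is $c_1\geq1$ with the following property. Let $v$ be a place, $Y\subset X_v$ a finite set, $o\in Y$, and $s\geq1$ an integer. There is a random map $\pi:Y\to X_v$ such that

{\rm (i)} $\pi o=o$, and $d_v(y,\pi y)\leq c_1s\log q_v$ for all $y\in Y$;

{\rm (ii)} $\Prob(\pi y=\pi y')\geq1/c_1$ whenever $d_v(y,y')\leq s\log q_v$.
\end{lemma}

\pf Let $\varpi$ be the inverse of a uniformizer if $v$ is finite, and the real number $e$ otherwise, so that $|\varpi|_v=q_v$. Let $N$ be the group of upper unitriangular matrices. By the Iwasawa decomposition, write each $y\in Y$ as $utU_v$ with $u\in N(K_v)$ and $t={\rm diag}(\varpi^{t_1},\ldots,\varpi^{t_n})$. Choose $\xi_1,\ldots,\xi_n$ independently and uniformly in $[0,2s)$, and attach to $y$ the integers and the matrix
\[
k_i=\Big\lfloor\frac{t_i+\xi_i}{2s}\Big\rfloor,\qquad a={\rm diag}\big(\varpi^{2sk_i-\kappa si}\big)_{1\leq i\leq n}.
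\]
Here $\kappa\geq5$ is an integer depending only on $n$, to be fixed below. Since $|t_i-2sk_i|\leq2s$, we have $d_v(y,uaU_v)\leq Cs\log q_v$.

Suppose that $y'=u't'U_v$ satisfies $d_v(y,y')\leq s\log q_v$. Every entry of $g=(ut)^{-1}u't'$ and of $g^{-1}$ then has absolute value at most $q_v^s$. The diagonal entries give $|t_i-t_i'|\leq s$. So with probability at least $2^{-n}$, the points $y$ and $y'$ receive the same matrix $a$. In that case put
\[
w=(ua)^{-1}u'a=(a^{-1}t)\,g\,(t'^{-1}a).
\]
This matrix is unitriangular, and for $i<j$
\begin{equation}\label{small}
|w_{ij}|_v\leq q_v^{5s-\kappa s(j-i)}\leq q_v^{5-\kappa}.
\end{equation}
If $v$ is finite, (\ref{small}) shows that $w\in U_v$, and we set $\pi y=uaU_v$.

If $v$ is infinite, let $\mathcal{O}$ be $\Z$ or $\Z[i]$ according as $v$ is real or complex. Let $\mathcal{F}\subset N(K_v)$ consist of the matrices whose entries above the diagonal have real and imaginary parts in $[-1/2,1/2)$. It is a fundamental domain of volume $1$ for $N(\mathcal{O})\backslash N(K_v)$. Fix an open neighbourhood $\mathcal{N}$ of the identity with $\mathcal{N}\mathcal{N}\subset\mathcal{F}$, and take $\kappa$ so large that (\ref{small}) forces $w\in\mathcal{N}$. Choose $b$ uniformly in $\mathcal{F}$, independently of the $\xi_i$, and write
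\[
b\,a^{-1}ua=\nu\delta,\qquad\nu\in N(\mathcal{O}),\quad\delta\in\mathcal{F}.
\]
Set $\pi y=ab^{-1}\nu U_v=ua\delta^{-1}U_v$. This point is at bounded distance from $uaU_v$. Given the $\xi_i$, the element $\delta$ is uniform in $\mathcal{F}$, so it lies in $\mathcal{N}$ with probability ${\rm vol}(\mathcal{N})$. When it does, $b\,a^{-1}u'a=\nu(\delta w)$ with $\delta w\in\mathcal{F}$, and hence $\pi y'=\pi y$.

In both cases, we finally replace the value $\pi o$ by $o$ wherever it occurs. This preserves coincidences and at most doubles the bound in (i).\qed

\begin{prop}\label{round}
There is $c_2\geq1$ with the following property. Let $Y\subset X$ be finite, $o\in X$, and $0<\theta\leq1$. There is a random map $\pi:Y\to X$ such that, for all $r\geq1$ and all $y,y'\in Y$ with $d(y,y')\leq r$,
\[
\Prob\big(\pi y=\pi y'\ \text{ and }\ d(y,\pi y)\leq c_2r+\theta\,d(y,o)\big)\geq e^{-C_\theta D\omega(r)}.
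\]
\end{prop}

\pf Put $\vartheta=\theta/(4c_1)$. Independently at each place $v$, choose an integer $s_v\geq0$ with
\[
\Prob(s_v=j)=\vartheta j^{-3}\qquad(j\geq1).
\]
Note that $\Ex s_v\leq2\vartheta$. If $s_v=0$, let $\pi_v$ be the identity. Otherwise let $\pi_v$ be the map of Lemma \ref{localround} at scale $s_v$, defined on the $v$-components of $Y\cup\{o\}$ and fixing $o_v$. Put $\pi y=(\pi_vy_v)_v$. This lies in $X$, since $y_v=o_v$ for almost all $v$.

Fix $y,y'$. Let $S$ consist of the infinite places together with the finite places at which $y_v\neq y_v'$. For $v\in S$, let $m_v$ be the least positive integer with $d_v(y_v,y_v')\leq m_v\log q_v$. Then
\begin{equation}\label{budget}
\sum_{v\in S}m_v\log q_v\leq Dr+D\leq2Dr .
\end{equation}
Consider the event that $s_v=m_v$ and $\pi_vy_v=\pi_vy_v'$ for every $v\in S$. Its probability is at least $\prod_{v\in S}\vartheta/(c_1m_v^3)$. On this event $\pi y=\pi y'$, and
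\[
d(y,\pi y)\leq2c_1r+\frac{c_1}{D}\sum_{v\notin S,\ y_v\neq o_v}s_v\log q_v .
\]
The last term is independent of the event. Each place occurring in it is finite and has $\log q_v\leq d_v(y_v,o_v)$, so its expectation is at most $\theta d(y,o)/2$. By Markov's inequality it is at most $\theta d(y,o)$ with probability at least $1/2$. We take $c_2=2c_1$, and it remains to show that
\[
\sum_{v\in S}(1+\log m_v)\leq CD\omega(r).
\]

Put $Q=8\sqrt r$. At the places with $q_v>Q$ we use $1+\log m_v\leq m_v$. By (\ref{budget}) they contribute at most $2Dr/\log Q$. There are at most $DQ$ places with $q_v\leq Q$, and at these we use $1+\log m_v\leq\log r+m_v/r$. By (\ref{budget}) they contribute at most $DQ\log r+2D/\log2$. Both contributions are at most $CD\omega(r)$.\qed

\subsection{\rm Centres}

The next lemma expresses the submodularity that underlies the canonical polygon of a lattice (see Grayson [5]).

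\begin{lemma}\label{join}
For any $z,z'\in X$ there are points $z\vee z'$ and $z\wedge z'$ of $X$ such that
\begin{align*}
\deg(z\vee z')+\deg(z\wedge z')&=\deg z+\deg z',\\
\deg(z\vee z')-\deg(z\wedge z')&=d(z,z'),
\end{align*}
and such that for every $y\in X$
\[
\ell(z\vee z',y)+\ell(z\wedge z',y)\leq\ell(z,y)+\ell(z',y)+2n .
\]
\end{lemma}

\pf We work at one place and drop the index $v$ from the points. Write $z=haU_v$ and $z'=hU_v$ with $a$ diagonal. Factor $a=a^+a^-$, where $a^+$ keeps the entries with $|a_i|_v>1$ and has $1$ in the other diagonal positions. Put $z\vee z'=ha^+U_v$ and $z\wedge z'=ha^-U_v$. The two identities are immediate.

If $v$ is finite, identify $gU_v$ with the lattice spanned by the columns of $g$. Then $\vee$ and $\wedge$ are sum and intersection, and $\ell_v(z,y)=\log[z+y:y]$. Put $M=z+y$ and $M'=z'+y$. We have $(z+z')+y=M+M'$ and $(z\cap z')+y\subset M\cap M'$. Since
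\[
[M+M':y]\,[M\cap M':y]=[M:y]\,[M':y],
\]
the inequality holds for $\ell_v$ with no error term.

If $v$ is infinite, attach to $x=gU_v$ the positive definite matrix $P_x=gg^*$. Comparing $\max(1,t)$ with $1+t$ gives
\begin{equation}\label{det}
0\leq\frac{\log q_v}{2}\log\frac{\det(P_x+P_y)}{\det P_y}-\ell_v(x,y)\leq\frac{\log q_v}{2}\,n\log2 .
\end{equation}
Put $M=P_z+P_y$, $M'=P_{z'}+P_y$ and $M''=P_{z\wedge z'}+P_y$. In the usual order on Hermitian matrices, $P_{z\vee z'}+P_y\leq M+M'$, while $M''\leq M$ and $M''\leq M'$. Therefore $M''^{-1}\geq(M^{-1}+M'^{-1})/2$. Taking determinants, we get
\[
\det(M+M')\det M''\leq2^n\det M\det M' .
\]
By (\ref{det}), the inequality holds for $\ell_v$ with an error of at most $\frac32n\log2\cdot\log q_v$. Summing over $v$ and dividing by $D$ proves the lemma.\qed

\bigskip

{\it Definition.} For a finite sequence $w=(y_1,\ldots,y_L)$ in $X$ and $0\leq\tau\leq1$, put
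\[
F_w(z,\tau)=\frac1L\sum_{t=1}^L\big((1-\tau)\ell(z,y_t)+\tau\ell(y_t,z)\big),\qquad\Phi_w(\tau)=\inf_{z\in X}F_w(z,\tau).
\]
We call $z$ a {\it $\tau$-centre} of $w$ if $F_w(z,\tau)\leq\Phi_w(\tau)+1$.

\bigskip

Centres exist, and the notion is invariant under $\GL_n(K)$. We now show that consecutive blocks of a stationary sequence have nearly the same centre, for a suitable block length.

\begin{prop}\label{centres}
Let $0<\epsilon\leq1$, and let $R$ be sufficiently large in terms of $n$ and $\epsilon$. Let $(y_t)_{t\geq1}$ be a stationary random sequence taking finitely many values in $X$, all within distance $R$ of a point $o$. There are $\tau\in[1/4,3/4]$ and a positive integer $L\leq C_\epsilon$ such that, however we choose a $\tau$-centre $z$ of $(y_1,\ldots,y_L)$ and a $\tau$-centre $z'$ of $(y_{L+1},\ldots,y_{2L})$,
\[
\Ex\,d(z,z')\leq\epsilon R .
\]
Moreover, every $\tau$-centre of a sequence of points within distance $R$ of $o$ lies within distance $5R$ of $o$.
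\end{prop}

\pf Let $w$ be a finite sequence within distance $R$ of $o$. If $\tau\in[1/4,3/4]$ and $z$ is a $\tau$-centre of $w$, then
\[
\tfrac14\big(d(z,o)-R\big)\leq F_w(z,\tau)\leq F_w(o,\tau)+1\leq\tfrac34R+1 .
\]
This gives the last assertion for $R\geq4$.

The function $\Phi_w$ is an infimum of affine functions, so it is concave, and it maps $[0,1]$ into $[0,R]$. Its slopes on $[1/8,7/8]$ are therefore at most $8R$ in absolute value. Put $m=\lceil48/\epsilon\rceil$ and $\sigma=1/(4m)$, and define
\[
\Delta_w(\tau)=2\Phi_w(\tau)-\Phi_w(\tau+\sigma)-\Phi_w(\tau-\sigma).
\]
Telescoping gives
\begin{equation}\label{telescope}
\sum_{i=m}^{3m}\Delta_w(i\sigma)\leq16\sigma R .
\end{equation}

By (\ref{degree}), $F_w(z,\tau)$ is the average over $t$ of $\ell(z,y_t)+\tau(\deg y_t-\deg z)$. For any $z,z''\in X$, Lemma \ref{join} therefore gives
\[
F_w(z\vee z'',\tau+\sigma)+F_w(z\wedge z'',\tau-\sigma)\leq F_w(z,\tau)+F_w(z'',\tau)+2n-\sigma d(z,z'').
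\]
The left side is at least $\Phi_w(\tau+\sigma)+\Phi_w(\tau-\sigma)$. If $z$ is a $\tau$-centre of $w$, it follows that
\begin{equation}\label{stable}
\sigma d(z,z'')\leq F_w(z'',\tau)-\Phi_w(\tau)+\Delta_w(\tau)+2n+1 .
\end{equation}

Now let $w$ and $w'$ be the first two blocks of length $2^j$ of the random sequence, with $\tau$-centres $z$ and $z'$. Let $z''$ be a $\tau$-centre of the concatenation $ww'$. Add the inequalities (\ref{stable}) for $w$ and for $w'$. Since $F_w+F_{w'}=2F_{ww'}$, we obtain
\begin{equation}\label{two}
\sigma d(z,z')\leq2\Phi_{ww'}(\tau)-\Phi_w(\tau)-\Phi_{w'}(\tau)+\Delta_w(\tau)+\Delta_{w'}(\tau)+4n+4 .
\end{equation}
The right side does not depend on the choice of centres. Put $\varphi_j(\tau)=\Ex\,\Phi_w(\tau)\in[0,R]$. By stationarity, the right side of (\ref{two}) has expectation
\[
2\big(\varphi_{j+1}(\tau)-\varphi_j(\tau)\big)+2\,\Ex\,\Delta_w(\tau)+4n+4 .
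\]
Average this over $0\leq j<m^2$ and over $\tau=i\sigma$ with $m\leq i\leq3m$. The first term telescopes in $j$, and (\ref{telescope}) bounds the second. So for some such $j$ and $\tau$,
\[
\Ex\,d(z,z')\leq\frac1\sigma\Big(\frac{2R}{m^2}+\frac{16\sigma R}{m}+4n+4\Big)=\frac{24R}{m}+16(n+1)m .
\]
This is at most $\epsilon R$ for large $R$, and $L=2^j\leq2^{m^2}$.\qed

\section{\rm Global estimates}\label{global}

Fix a subgroup $\Gamma\subset\GL_n(K)$. We introduce a class of operators that contains the convolutions and is stable under the construction of sub-section \ref{halving}.

\bigskip

{\it Definition.} A {\it kernel} consists of a set $V$ on which $\Gamma$ acts freely with finitely many orbits, a $\Gamma$-equivariant map $x\mapsto\bar x$ from $V$ to $X$, and a $\Gamma$-invariant function $T:V\times V\to[0,\infty)$ supported on finitely many orbits. We call $\bar x$ the {\it position} of $x$. The kernel has {\it range} $r$ if $T(x,x')=0$ whenever $d(\bar x,\bar x')>r$. We put
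\[
\|T\|^2=\sum_{(x,x')\in\Gamma\backslash(V\times V)}T(x,x')^2=\sum_{x\in\Gamma\backslash V}\ \sum_{x'\in V}T(x,x')^2
\]
and
\[
\lambda(T,R)=\sup_\phi\sum_{x,x'}T(x,x')\phi(x)\phi(x').
\]
The supremum is over all finitely supported $\phi\geq0$ with $\sum\phi(x)^2\leq1$ whose support has its positions in some closed ball of radius $R$. Finally, $\beta(R)\in[0,\infty]$ is the supremum of $\lambda(T,R)/\|T\|$ over all non-zero kernels.

\bigskip

The number $\lambda(T,R)$ is finite because the row and column sums of $T$ are bounded. If $T$ is symmetric and $\Omega\subset V$ is a finite set with positions in a ball of radius $R$, then the restriction $T_\Omega$ of $T$ to $\Omega\times\Omega$ has operator norm at most $\lambda(T,R)$. Both $\lambda(T,R)$ and $\beta(R)$ are non-decreasing in $R$.

Our aim is to prove that $\beta(R)\leq e^{CD\omega(R)}$. We begin with bounded $R$. This is the only step at which unipotent elements matter, and the argument with traces goes back to Burnside.

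\begin{prop}\label{base}
If $\Gamma$ has no unipotent element other than the identity, then $\beta(R)\leq e^{C_RD}$.
\end{prop}

\pf Fix $o\in X$ and put $\Sigma=\{\gamma\in\Gamma:d(\gamma o,o)\leq2R\}$. Let $\Omega\subset V$ be finite, with positions within distance $R$ of $o$. If $x$ and $\gamma x$ both lie in $\Omega$, then $\gamma\in\Sigma$. So each orbit of $\Gamma$ meets $\Omega\times\Omega$ at most $|\Sigma|$ times, and the Hilbert--Schmidt norm of $T_\Omega$ is at most $|\Sigma|^{1/2}\|T\|$. It suffices to show that $|\Sigma|\leq e^{C_RD}$ uniformly in $o$.

The set $\Sigma$ contains the identity and is closed under inversion. The $K$-algebra $\mathcal{A}$ that it generates has a basis $b_1,\ldots,b_k$, with $k\leq n^2$, consisting of products of at most $n^2$ elements of $\Sigma$. We claim that the map $\gamma\mapsto(\tr\gamma b_i)_i$ is injective on $\Sigma$. If $\gamma$ and $\gamma'$ have the same image, then $\tr\gamma a=\tr\gamma'a$ for all $a\in\mathcal{A}$. Put $u=\gamma^{-1}\gamma'$ and take $a=u^j\gamma^{-1}$. This gives $\tr u^j=\tr u^{j+1}$ for all $j\geq0$. Every power of $u$ thus has trace $n$, so $u$ is unipotent, and $u=1$.

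The trace is invariant under conjugation. Hence for any $g\in\GL_n(K)$,
\[
\frac1D\sum_v\log^+|\tr g|_v\leq\log n+\ell(go,o).
\]
Each $\tr\gamma b_i$ therefore has logarithmic height at most $h=\log n+2(n^2+1)R$. It remains to check that $K$ has at most $e^{C_hD}$ elements $\alpha$ of logarithmic height at most $h$.

The denominator ideal $\mathfrak{b}$ of $\alpha$ has norm at most $e^{hD}$. There are at most $e^{2hD}\zeta_K(2)\leq(2e^{2h})^D$ such ideals. At each infinite place put $k_v=\lceil\log^+|\alpha|_v/\log q_v\rceil$. Then $\sum_{v|\infty}k_v\log q_v\leq(h+1)D$, so there are at most $2^{(h+2)D}$ possible vectors $(k_v)$. Fix $\mathfrak{b}$ and $(k_v)$. At each infinite place $\alpha$ lies in the interval or disc of Euclidean radius $e^{k_v}$ about $0$. Cut this set into at most $C_hq_v^{k_v}$ pieces of diameter less than $e^{-h}$. There are at most $e^{C_hD}$ ways to choose one piece at each infinite place. Two elements of $\mathfrak{b}^{-1}$ lying in the same pieces differ by an element of $\mathfrak{b}^{-1}$ of absolute norm less than $e^{-hD}\leq1/{\rm N}\mathfrak{b}$, and so they are equal.\qed

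\bigskip

Rounding allows us to shrink the ball in $\lambda(T,R)$ until it is comparable to the range of $T$. Put $c_3=c_2+1$.

\begin{lemma}\label{localize}
Let $T$ be a kernel of range $r\geq1$, and let $0<\theta\leq1$. Then
\[
\lambda(T,R)\leq e^{C_\theta D\omega(r)}\,\lambda(T,\,c_3r+\theta R).
\]
\end{lemma}

\pf Let $\phi$ be admissible for $\lambda(T,R)$, the ball being centred at $o$. Apply Proposition \ref{round} to the positions of its support. Put $R'=c_3r+\theta R$. For $z\in X$, let $\phi_z$ be the restriction of $\phi$ to those $x$ with $\pi\bar x=z$ and $d(\bar x,z)\leq R'$. The $\phi_z$ have disjoint supports, so
\[
\sum_z\sum_{x,x'}T(x,x')\phi_z(x)\phi_z(x')\leq\lambda(T,R').
\]
By Proposition \ref{round}, each non-zero term $T(x,x')\phi(x)\phi(x')$ appears on the left with probability at least $e^{-C_\theta D\omega(r)}$. Taking expectations proves the lemma.\qed

\subsection{\rm Halving the radius}\label{halving}

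Lemma \ref{localize} cannot go below the range of the kernel. To get further, we raise the kernel to a bounded power and move both ends of each path close to its centre. The result is a kernel of much smaller range, for which the ratio of $\lambda$ to $\|\cdot\|$ is nearly as large as before.

\begin{prop}\label{halve}
There is $R_0\geq4$, depending only on $n$, such that for every subgroup $\Gamma\subset\GL_n(K)$ and every $R\geq R_0$,
\[
\beta(R)\leq e^{CD\omega(R)}\beta(R/2).
\]
\end{prop}

\pf Put
\[
R_1=4c_3R,\qquad r=4\epsilon R_1,\qquad\rho=c_2r+6\epsilon R_1,
\]
where $\epsilon>0$ depends only on $n$ and is so small that
\begin{equation}\label{choice}
2c_3\rho+6\epsilon R_1\leq R/2 .
\end{equation}
In particular $r\leq\rho\leq R/4$. We take $R_0$ so large that $r\geq1$ and that Proposition \ref{centres} applies with this $\epsilon$ and the radius $R_1$.

Let $T$ be a kernel with $\lambda(T,R)>0$. Delete its entries at pairs whose positions are more than $2R$ apart, and then average it with its transpose. Neither operation changes $\lambda(T,R)$ or increases $\|T\|$. So we may assume that $T$ is symmetric and has range $2R$.

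\medskip

{\it Step 1: a stationary chain.} Choose a finite set $\Omega\subset V$, with positions within distance $R_1$ of a point $o$, such that the largest eigenvalue $\lambda$ of $T_\Omega$ is at least $\lambda(T,R_1)/2$. Lemma \ref{localize} with $\theta=1/4$ gives
\begin{equation}\label{compare}
\lambda(T,R)\leq2\lambda,\qquad\lambda(T,2R_1)\leq e^{CD\omega(R)}\lambda .
\end{equation}
Let $\phi\geq0$ be a unit eigenvector for $\lambda$. We replace $\Omega$ by the support of $\phi$. There is a stationary Markov chain $(x_t)_{t\geq0}$ on $\Omega$ with invariant law $\phi^2$ and transition probabilities $T(x,x')\phi(x')/(\lambda\phi(x))$. Apply Proposition \ref{centres} to $(\bar x_t)$, and let $\tau$ and $L\leq C$ be the numbers it provides. For $w=(x_0,\ldots,x_L)\in V^{L+1}$ write $T(w)=\prod_{t=1}^LT(x_{t-1},x_t)$. The first $L$ steps of the chain have the law
\begin{equation}\label{law}
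P(w)=\lambda^{-L}\phi(x_0)T(w)\phi(x_L)\qquad(w\in\Omega^{L+1}).
\end{equation}

Let $\mathcal{W}$ be the set of all $\Gamma$-translates of paths in $\Omega^{L+1}$. Since $\Gamma$ acts freely on $\mathcal{W}$, we may choose for each $w\in\mathcal{W}$ a $\tau$-centre $z(w)$ of $(\bar x_1,\ldots,\bar x_L)$ in such a way that $z(\gamma w)=\gamma z(w)$. The finite set $Z=z(\Omega^{L+1})$ lies within distance $5R_1$ of $o$.

\medskip

{\it Step 2: either end of a path predicts its centre.} Let $w=(x_0,\ldots,x_L)$ and $w'=(x_L,\ldots,x_{2L})$ be consecutive blocks of the chain. By Proposition \ref{centres}, $\Ex\,d(z(w),z(w'))\leq\epsilon R_1$. Given $x_L=x$, the two centres are independent. Let $z^+(x)\in Z$ minimize the conditional expected distance to $z(w')$, and let $z^-(x)\in Z$ minimize the conditional expected distance to $z(w)$. By conditional independence and stationarity,
\[
\Ex\,d\big(z(w),z^+(x_0)\big)\leq\epsilon R_1,\qquad\Ex\,d\big(z(w),z^-(x_L)\big)\leq\epsilon R_1 .
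\]
So with $P$-probability at least $1/2$,
\begin{equation}\label{predict}
d\big(z(w),z^+(x_0)\big)\leq r\qquad\text{and}\qquad d\big(z(w),z^-(x_L)\big)\leq r .
\end{equation}

\medskip

{\it Step 3: making the prediction exact.} For $x\in V$, let $Y_x$ be the union of the sets $\gamma Z$ over those $\gamma\in\Gamma$ with $x\in\gamma\Omega$. It is finite, it lies within distance $6R_1$ of $\bar x$, and $Y_{\gamma x}=\gamma Y_x$. It contains the centre of every path in $\mathcal{W}$ that begins or ends at $x$, and it contains $Z$ if $x\in\Omega$.

For one $x$ in each orbit, take two independent copies $\pi_x^+,\pi_x^-:Y_x\to X$ of the random map of Proposition \ref{round}, with base point $\bar x$ and $\theta=\epsilon$. Take these independently for different orbits, and extend them to all of $V$ by the rule $\pi^\pm_{\gamma x}(\gamma y)=\gamma\pi_x^\pm(y)$. Since $\Gamma$ acts by isometries, the conclusion of Proposition \ref{round} holds for every $\pi_x^\pm$. For $w=(x_0,\ldots,x_L)\in\mathcal{W}$ put
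\[
\zeta^+(w)=\pi^+_{x_0}z(w),\qquad\zeta^-(w)=\pi^-_{x_L}z(w).
\]
Call $w$ {\it good} if both points are within distance $\rho$ of $z(w)$. This property is $\Gamma$-invariant. Call $w\in\Omega^{L+1}$ {\it matched} if it is good and
\[
\zeta^+(w)=\pi^+_{x_0}z^+(x_0),\qquad\zeta^-(w)=\pi^-_{x_L}z^-(x_L).
\]
The maps $\pi^+_{x_0}$ and $\pi^-_{x_L}$ are independent. By Proposition \ref{round}, a given path satisfying (\ref{predict}) is therefore matched with probability at least $e^{-CD\omega(R)}$. Hence we may fix the maps $\pi_x^\pm$ so that
\begin{equation}\label{matched}
\sum_{w\ \rm matched}P(w)\geq e^{-CD\omega(R)} .
\end{equation}

\medskip

{\it Step 4: the new kernel.} Let $V'$ be the set of triples $(\pm,x,\zeta)$ with $x\in V$ and $\zeta\in\pi_x^\pm(Y_x)$. The group $\Gamma$ acts freely on $V'$ with finitely many orbits. We define the position of $(\pm,x,\zeta)$ to be $\zeta$. Put
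\[
T'\big((+,x,\zeta),(-,x',\zeta')\big)=\sum_wT(w),
\]
the sum being over the good $w\in\mathcal{W}$ from $x$ to $x'$ with $\zeta^+(w)=\zeta$ and $\zeta^-(w)=\zeta'$. Let all other entries of $T'$ be zero. Then $T'$ is a kernel of range $2\rho$.

We first bound $\|T'\|$ from above. Fix $x\in V$, and let $\Omega_x$ be the finite set consisting of $x$ and the vertices of all paths in $\mathcal{W}$ that begin at $x$. Each such path lies in a translate of $\Omega$, so the positions of $\Omega_x$ are within distance $2R_1$ of $\bar x$. All terms being non-negative, we have
\begin{align*}
\sum_{\zeta,x',\zeta'}T'\big((+,x,\zeta),(-,x',\zeta')\big)^2
&\leq\sum_{x'\in\Omega_x}(T_{\Omega_x}^L)(x,x')^2\\
&\leq\lambda(T,2R_1)^{2L-2}\sum_{x'\in V}T(x,x')^2 .
\end{align*}
Summing over $x\in\Gamma\backslash V$, and using (\ref{compare}) together with $L\leq C$, we find
\begin{equation}\label{HS}
\|T'\|\leq e^{CD\omega(R)}\lambda^{L-1}\|T\| .
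\end{equation}

We now bound $\lambda(T',R/2)$ from below. For $x\in\Omega$ and either sign, put
\[
\psi\big(\pm,x,\pi_x^\pm z^\pm(x)\big)=\phi(x)/\sqrt2
\]
if the position of this triple is within distance $6R_1$ of $o$. Let $\psi$ vanish elsewhere, so that $\sum\psi^2\leq1$. For a matched path $w$, both $\zeta^+(w)$ and $\zeta^-(w)$ are within distance $5R_1+\rho\leq6R_1$ of $o$. Such a path therefore contributes $\phi(x_0)T(w)\phi(x_L)/2$ to the quadratic form of $T'$ at $\psi$. By (\ref{law}) and (\ref{matched}),
\[
\lambda(T',6R_1)\geq e^{-CD\omega(R)}\lambda^L .
\]
Apply Lemma \ref{localize} to $T'$ with $\theta=\epsilon$. In view of (\ref{choice}), it gives
\begin{equation}\label{lower}
\lambda(T',R/2)\geq e^{-CD\omega(R)}\lambda^L .
\end{equation}

Since $\lambda(T',R/2)\leq\beta(R/2)\|T'\|$, the estimates (\ref{HS}) and (\ref{lower}) yield
\[
\lambda\leq e^{CD\omega(R)}\beta(R/2)\|T\|.
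\]
The first inequality in (\ref{compare}) completes the proof.\qed

\bigskip

We can now prove Theorem \ref{main}. For $R\geq4$ one has $\omega(R/2)\leq\frac34\omega(R)$. So when Proposition \ref{halve} is iterated, the exponents are dominated by a geometric series. We iterate until the radius falls below $R_0$ and then apply Proposition \ref{base}. The result is
\begin{equation}\label{beta}
\beta(R)\leq e^{CD\omega(R)}\qquad(R\geq1).
\end{equation}

Let $o\in X$ be the class of the identity. For $\gamma\in\GL_n(K)$ we have $\ell(\gamma o,o)\leq n\log(nH(\gamma))$, and $\deg(\gamma o)=0$ by the product formula. Hence $d(\gamma o,o)\leq2n\log(nH(\gamma))$ by (\ref{degree}).

In the theorem we may assume that $f,g\geq0$ and $\|f\|_2=\|g\|_2=1$. Take $V=\Gamma$, with $\bar x=xo$ and $T(x,x')=g(x^{-1}x')$. Then $\|T\|=1$. The function
\[
\phi=\frac12\Big(f+\frac{f*g}{\|f*g\|_2}\Big)
\]
has norm at most $1$, and the positions of its support are within distance $R=4n\log(nH)$ of $o$. Therefore
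\[
\frac14\|f*g\|_2\leq\sum_{x,x'}T(x,x')\phi(x)\phi(x')\leq\beta(R).
\]
Since $\omega(R)\leq C\log H/\log\log H$ for $H\geq3$, Theorem \ref{main} follows from (\ref{beta}).\qed

\subsection{\rm Proof of Corollaries \ref{iff}, \ref{products} and \ref{examples}}\label{cor-proofs}

Let $\Gamma$ be as in Theorem \ref{main}, and let $A,B\subset\Gamma$ be non-empty sets of height at most $H$. The theorem, applied to $1_A$ and $1_B$, and the Cauchy--Schwarz inequality give
\begin{equation}\label{energy}
\frac{|A|^2|B|^2}{|AB|}\leq E(A,B)\leq\exp\Big(2c_nD\,\frac{\log H}{\log\log H}\Big)|A||B| .
\end{equation}

This proves one direction of Corollary \ref{iff}. For the other, suppose that the group contains a unipotent element $u\neq1$, and put $A=\{u,u^2,\ldots,u^M\}$. The entries of $u^j$ are polynomials in $j$ of degree less than $n$, so $A$ has height $O_u(M^n)$. But $|A|=M$ and $|AA|<2M$, whence $E(A,A)\geq M|A|^2/2$. The divisor bound in mean square thus fails for every $\epsilon<1/n$.

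For Corollary \ref{products}, note that $H(\gamma\gamma')\leq nH(\gamma)H(\gamma')$. Each of the sets $A_1\cdots A_j$ therefore has height at most $(nH)^k$. We apply (\ref{energy}) to $A_1\cdots A_j$ and $A_{j+1}$ for $1\leq j<k$, and multiply the resulting inequalities.

In Corollary \ref{examples}(i), a real orthogonal matrix is diagonalizable over $\mathbb{C}$, so it is unipotent only if it is the identity. The entries of a rational orthogonal matrix are at most $1$ in absolute value, so its height is its least common denominator. In case (ii), let $n$ be the dimension of the algebra, and embed its multiplicative group in $\GL_n(\Q)$ by the regular representation. The elements of $A$ and $B$ then have height $O(H)$. If $u$ is unipotent, then $(u-1)^n=0$, and in a division algebra this forces $u=1$. In both cases the corollary follows from (\ref{energy}).\qed

\begin{center}
{\sc References}
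\end{center}

[1] E. Breuillard, B. Green and T. Tao, {\it Approximate subgroups of linear groups,} Geom. Funct. Anal. {\bf 21} (2011), 774--819.

\medskip

[2] T. Browning, N. P. Kalinin, A. Ostafe, D. Schindler and L. Wurzinger, {\it The divisor function for matrices,} arXiv:2608.25078.

\medskip

[3] M.-C. Chang, {\it Product theorems in ${\rm SL}_2$ and ${\rm SL}_3$,} J. Inst. Math. Jussieu {\bf 7} (2008), 1--25.

\medskip

[4] X. Chen, R. Tessera, X. Wang and G. Yu, {\it Metric sparsification and operator norm localization,} Adv. Math. {\bf 218} (2008), 1496--1511.

\medskip

[5] D. Grayson, {\it Reduction theory using semistability,} Comment. Math. Helv. {\bf 59} (1984), 600--634.

\medskip

[6] U. Haagerup, {\it An example of a non nuclear $C^*$-algebra, which has the metric approximation property,} Invent. Math. {\bf 50} (1979), 279--293.

\medskip

[7] G. H. Hardy and E. M. Wright, {\it An introduction to the theory of numbers,} sixth edition, Oxford University Press, 2008.

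\medskip

[8] V. Lafforgue, {\it A proof of property (RD) for cocompact lattices of ${\rm SL}(3,\mathbb{R})$ and ${\rm SL}(3,\mathbb{C})$,} J. Lie Theory {\bf 10} (2000), 255--267.

\medskip

[9] U. Lang and T. Schlichenmaier, {\it Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions,} Int. Math. Res. Not. {\bf 2005}, no. 58, 3625--3655.

\medskip

[10] Q. Ma, S. Tiwari and G. Yu, {\it Decay rate and the Baum--Connes conjecture for high rank cocompact lattices,} arXiv:2612.24252.

\medskip

[11] J. Ramagge, G. Robertson and T. Steger, {\it A Haagerup inequality for $\widetilde A_1\times\widetilde A_1$ and $\widetilde A_2$ buildings,} Geom. Funct. Anal. {\bf 8} (1998), 702--731.

\medskip

[12] A. Razborov, {\it A product theorem in free groups,} Ann. of Math. (2) {\bf 179} (2014), 405--429.

\medskip

[13] A. Valette, {\it Introduction to the Baum--Connes conjecture,} Lectures in Mathematics ETH Z\"urich, Birkh\"auser, 2002.

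\end{document}
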